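\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}

\title{Slab percolation relative to a subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a Cayley graph of a finitely generated group, and let $H$ be a subgroup. We show that the critical probability for bond percolation on the $k$-neighbourhood of $H$ converges, as $k \to \infty$, to the threshold above which some cluster in $G$ contains infinitely many elements of $H$. The one exclusion is the case where every finitely generated subgroup of $H$ is virtually cyclic; then all the neighbourhoods have critical probability~$1$. This extends the slab theorem of Grimmett and Marstrand from $\Z^2 \subset \Z^d$ to arbitrary groups, with no assumption of amenability or of uniqueness of the infinite cluster. The proof iterates an exploration due to Diskin, Easo, Radhakrishnan, Sudakov and Tassion, and applies to orbits of automorphism groups in any connected, locally finite graph.
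\end{abstract}

\section{Introduction and statement of results}

Grimmett and Marstrand \cite{GM90} proved that for $d \geq 3$, the critical probability of the slab $\Z^2 \times \{-k,\ldots,k\}^{d-2}$ tends to that of $\Z^d$ as $k \to \infty$. Their theorem turns the existence of an infinite cluster into information about a region of bounded thickness, and much of the theory of supercritical percolation on $\Z^d$ is built on it.

A slab in $\Z^d$ is a bounded neighbourhood of a subgroup. One can therefore ask, in any Cayley graph $G$ and for any subgroup $H$, what happens to the critical probability of the $k$-neighbourhood of $H$ as $k$ grows. The limit need not be $p_c(G)$, since in a non-amenable graph the infinite clusters may all move away from $H$. In this paper we identify the limit for every $G$ and $H$. It is the {\em relative critical probability} introduced by Hutchcroft and Pan \cite{HP24}, except for a class of subgroups where it is trivially equal to $1$.

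Here is the setting. All graphs are countable and locally finite. We write $\Pr_p$ for Bernoulli bond percolation with parameter $p$. For a graph $X$, let $p_c(X)$ be the infimum of those $p$ for which $X$ has an infinite cluster with positive probability, with the convention $\inf \varnothing = 1$. Let $G$ be a connected graph and $A$ a set of vertices. Following \cite{HP24}, set
\[
p_c(A;G) := \inf \{ p : \Pr_p[\text{some cluster $K$ of $G$ has } |K \cap A| = \infty] > 0 \}.
\]
For $k \geq 0$, the {\em slab} $S_k(A)$ is the subgraph of $G$ induced by the vertices at distance at most $k$ from $A$.

We take $A$ to be an {\em orbit}, that is, the set of images of a vertex $o$ under some group of automorphisms of $G$. The graph $G$ itself need not be transitive. The components of $S_k(A)$ are then quasi-transitive and isomorphic to one another. Call $A$ {\em thin} if, for every $k$, the balls of radius $n$ in $S_k(A)$ have $O(n)$ vertices. In that case $p_c(S_k(A)) = 1$ for all $k$, because each vertex is surrounded by infinitely many disjoint cutsets of bounded size. Our main result covers every other orbit.

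\begin{Theorem}
\label{t:main}
Let $A$ be an orbit in a connected graph $G$, and suppose $A$ is not thin. Then
\begin{align}
\lim_{k \to \infty} p_c(S_k(A)) = p_c(A;G).
\label{e:main}
\end{align}
\end{Theorem}

For groups the result takes the following form. We write $p_u(G)$ for the infimum of those $p$ for which $G$ almost surely has a unique infinite cluster, and we count finite groups as virtually cyclic.

\begin{Corollary}
\label{c:groups}
Let $G$ be a Cayley graph of a finitely generated group $\Gamma$, and let $H$ be a subgroup of $\Gamma$. If all finitely generated subgroups of $H$ are virtually cyclic, then $p_c(S_k(H)) = 1$ for all $k$. Otherwise $p_c(S_k(H)) \to p_c(H;G)$, and this limit equals
\begin{itemize}
\item[(i)] $p_c(G)$, if $\Gamma$ is amenable, or if $H$ is normal and $\Gamma/H$ is amenable;
\item[(ii)] $p_u(G)$, if $H$ is amenable and normal.
\end{itemize}
\end{Corollary}

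For example, if $Y$ is a Cayley graph of any group that is not virtually cyclic, then by (i),
\[
\lim_{k \to \infty} p_c(Y \times \{0,\ldots,k\}) = p_c(Y \times \N) = p_c(Y \times \Z).
\]
If $T$ is a regular tree of degree at least $3$, with ball $B_k$ of radius $k$, then by (ii) we have $p_c(B_k \times \Z^2) \to p_u(T \times \Z^2)$. This limit is strictly greater than $p_c(T \times \Z^2)$, by \cite{H20}. A further application, given in Section \ref{s:applications}, is a bound on the probability that a cluster meets $A$ in a large finite set, valid for all $p > p_c(A;G)$.

The original proof in \cite{GM90} depends on the reflections and rotations of $\Z^d$. Martineau and Tassion \cite{MT17} dispensed with these for abelian Cayley graphs. Contreras, Martineau and Tassion \cite{CMT24} developed a static renormalization for all transitive graphs of polynomial growth, which yields the slab theorem on $\Z^d$ among other things. Beyond polynomial growth, Easo and Hutchcroft \cite{EH23} proved that $p_c$ is continuous under local convergence of transitive graphs that are not one-dimensional. That theorem applies to the products of $Y$ with long cycles, but not to the slabs above, which are not transitive. Hutchcroft and Pan \cite{HP24} proved versions relative to a subgroup of several classical results, including the Burton--Keane theorem and subcritical sharpness. As far as we know, the relative version of the slab theorem was open. We know of no earlier proof even for $Y \times \Z$ with $Y$ of intermediate growth, or for $T \times \Z^2$.

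Our main tool comes from the proof of supercritical sharpness on transitive graphs by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}, who also recover the slab theorem on $\Z^d$. They look for a seed midway between two sets, explore its cluster, and attach that cluster by sprinkling. (Seeds and sprinkling were already used in \cite{GM90}, and a related use of mid-points appears in \cite{EST25}.) Sections \ref{s:seed} and \ref{s:contacts} are an adaptation of their argument, which we give in full because we change it in two ways. First, our seeds are paths in a fixed thin slab $F$, and only the isoperimetry of $F$ is used, although the clusters are explored in a much thicker slab. Second, we aim the exploration at a ghost field (as in \cite{AB87}) supported on $F$, rather than at infinity. The hypothesis then concerns only finite clusters, and the conclusion is a stronger statement of the same type. Iterating with summable sprinkling gives a finite-size criterion, Theorem \ref{t:criterion}.

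Iterations with summable sprinkling also occur in \cite{EH23}. A finite-size criterion in terms of open clusters of prescribed size is used in \cite[Proposition 4.1]{Ext26} to prove locality for long-range percolation. We make no claim of novelty for Theorem \ref{t:criterion} when $F$ is the whole graph. The point here is that nothing is assumed about the graph away from $F$, so that the boundary of the slab plays no role.

We consider only bond percolation. We obtain no rate of convergence in \eqref{e:main}, and we do not determine what happens at $p = p_c(A;G)$.

\section{Preliminaries and lemmata}
\label{s:prelim}

In this section $G$ and $A$ are as in Theorem \ref{t:main}. Fix $r$ such that the components of $S_r(A)$ have superlinear growth, and set $F := S_r(A)$. The group defining $A$ has finitely many orbits on the vertices of each slab. In particular, balls of a given radius in $G$ centred in a given slab have bounded size.

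For a finite set $W \subset V(F)$, let $\partial_F W$ be the set of edges of $F$ with exactly one end in $W$. For real $m \geq 1$, define
\begin{align}
\Phi(m) := \min \{ |\partial_F W| : W \subset V(F), \ m \leq |W| < \infty \}.
\label{e:Phi}
\end{align}

\begin{Lemma}
\label{l:iso}
There exists $\kappa > 0$ such that $\Phi(m) \geq \kappa m^{1/2}$ for all $m \geq 1$.
\end{Lemma}

\begin{proof}
Each component of $F$ is quasi-isometric to a transitive graph of superlinear growth. By the theorems of Gromov and Trofimov \cite{Gro81,Tro85}, the balls of radius $n$ in such a graph have at least $cn^2$ vertices, for some $c>0$. The inequality of Coulhon and Saloff-Coste \cite{CSC93}, in its version for transitive graphs \cite[Lemma 10.46]{LP}, says that a finite set $W$ has boundary of size at least $|W|/(2R)$, where $R$ is the least radius of a ball with at least $2|W|$ vertices. So the boundary has size at least a constant times $|W|^{1/2}$. Such a bound is preserved by quasi-isometries between graphs of bounded degree. Finally, sum over the components of $F$, using subadditivity of the square root.
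\end{proof}

\begin{Lemma}
\label{l:return}
Let $k \geq 0$ and $p>0$. For percolation on $S_k(A)$, almost surely every infinite cluster contains infinitely many vertices of $A$.
\end{Lemma}

\begin{proof}
For each vertex $y$ of $S_k(A)$, fix a shortest path $P_y$ from $y$ to $A$. It lies in $S_k(A)$, has at most $k$ edges, and meets boundedly many of the other paths. So we can split the vertices $y$ into finitely many classes, within each of which the paths are vertex-disjoint.

Fix a class and a vertex $x$. Explore the cluster of $x$ breadth first, examining only edges at vertices already found, with one exception: on first finding a vertex of a path $P_y$ with $y$ in the class, examine all edges of $P_y$ at once. None of these has been examined before. Hence with conditional probability at least $p^k$ they are all open, and then the end of $P_y$ in $A$ belongs to the cluster.

If the cluster is infinite, then for some class there are infinitely many such trials. By the conditional Borel--Cantelli lemma, infinitely many of them succeed, and they give distinct vertices of $A$.
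\end{proof}

The next lemma is our only use of the assumption $p > p_c(A;G)$. It is important that $v$ does not depend on $M$.

\begin{Lemma}
\label{l:start}
Let $p > p_c(A;G)$ and $\delta > 0$. There exists $v \in \N$ such that for every $M<\infty$ there exists $k \geq r$ with the following property. For every set $W$ of $v$ vertices of $F$, with $\Pr_p$-probability at least $1-\delta$ some vertex of $W$ is connected in $S_k(A)$ to at least $M$ vertices of $A$.
\end{Lemma}

\begin{proof}
For $x \in V(F)$, let $E_x$ be the event that the cluster of $x$ in $G$ contains infinitely many vertices of $A$. Since $A$ is a single orbit, $\Pr_p[E_o] > 0$. By the Harris inequality, $\Pr_p[E_x] \geq \theta := p^r \Pr_p[E_o]$ for all $x \in V(F)$.

Let $\rho := \theta \min(\delta,1)/8$. As there are finitely many orbits on $V(F)$, we can find $R$, and events $E'_x$ determined by the edges in the ball of radius $R$ about $x$, such that $\Pr_p[E_x \triangle E'_x] \leq \rho$ for all $x \in V(F)$. Let $\Delta$ bound the size of the balls of radius $2R$ centred in $F$. Given $W \subset V(F)$ with $|W| = v$, let $Z$ and $Z'$ be the proportions of $x \in W$ for which $E_x$, respectively $E'_x$, occurs. Then $\E_p[Z'] \geq 3\theta/4$, the variance of $Z'$ is at most $\Delta/v$, and $\E_p|Z - Z'| \leq \rho$. Therefore
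\[
\Pr_p[Z = 0] \leq \Pr_p[Z' \leq \theta/2] + \Pr_p[|Z - Z'| \geq \theta/2]
\leq \frac{16 \Delta}{\theta^2 v} + \frac{\delta}{4}.
\]
Choose $v$ so that the right side is at most $\delta/2$.

Now fix $M$, and let $E_x^k$ be the event that $x$ is connected in $S_k(A)$ to at least $M$ vertices of $A$. These events increase with $k$, and their union contains $E_x$. Using again the finiteness of the number of orbits, we can choose $k \geq r$ with $\Pr_p[E_x \setminus E_x^k] \leq \delta/(2v)$ for all $x \in V(F)$. The union bound completes the proof.
\end{proof}

\section{Algorithm: Choosing a seed}
\label{s:seed}

From here until the end of the proof of Theorem \ref{t:criterion}, no symmetry is assumed. We let $X$ be any graph and $F$ any subgraph with infinitely many vertices, and define $\Phi$ by \eqref{e:Phi}. Eventually $X$ will be a thick slab.

It is convenient to use rates. We write $\Pr^\beta$ and $\E^\beta$ for percolation on $X$ with $p = 1 - e^{-\beta}$. For finite non-empty $W \subset V(X)$, let $K_W$ be the union of the clusters that meet $W$, and set
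\[
N_W := \begin{cases} |K_W \cap V(F)| & \text{if $K_W$ is finite}, \\ \infty & \text{otherwise}. \end{cases}
\]
This is an increasing function of the configuration. By a {\em $v$-path} we mean the vertex set of a self-avoiding path in $F$ with $v$ vertices.

Fix $\beta, h > 0$, $v \in \N$, and $\eta \in (0,1]$ with $\eta\beta \leq 1$. Define
\begin{align}
b := \eta \beta, \qquad
\delta := (b/12)^{2/\eta}, \qquad
\ell := \lceil (2/b)^v \log (12/b) \rceil, \qquad
c := \frac{b}{2\ell+2}.
\label{e:constants}
\end{align}
Throughout this section and the next we assume, with $e^{-\infty} := 0$, that
\begin{align}
\E^\beta [ e^{-h N_\pi} ] \leq \delta \quad \text{for every $v$-path } \pi.
\label{e:hyp}
\end{align}

We work in a finite network. Given a finite set $\Lambda \subset V(X)$, form a multigraph on $\Lambda \cup \{\gh\}$ as follows. Keep the edges of $X$ with at least one end in $\Lambda$, and identify all vertices outside $\Lambda$ with the new vertex $\gh$. Call these edges {\em real}, and give each the rate $J_e := \beta$. Then join each vertex of $\Lambda \cap V(F)$ to $\gh$ by an additional {\em ghost edge} of rate $J_e := h$.

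In a {\em $\lambda$-configuration} each edge $e$ of the network is open with probability $1 - e^{-\lambda J_e}$, independently of the others. The union of an independent $\lambda$-configuration and $\lambda'$-configuration is a $(\lambda+\lambda')$-configuration. For $W \subset \Lambda$ and $m \geq 0$, the probability that in a $\lambda$-configuration the set $W$ is connected to at least $m$ vertices of $F$, but not to $\gh$, equals
\begin{align}
\E^{\lambda\beta} \big[ e^{-\lambda h N_W} \1\{K_W \subset \Lambda, \ N_W \geq m\} \big].
\label{e:ghost}
\end{align}
Thus by \eqref{e:hyp}, in a $1$-configuration each $v$-path in $\Lambda$ is connected to $\gh$ with probability at least $1 - \delta$.

For disjoint vertex sets $B, B'$ of the network, let $e(B,B')$ be the number of real edges between them, and let $J(B,B')$ be the total rate of all edges between them.

Suppose we are given disjoint sets $C \subset \Lambda$ and $K \subset \Lambda \cup \{\gh\}$, with $\gh \in K$. Put $U := \Lambda \setminus (C \cup K)$. Let $\omega$ be a $1$-configuration. For $B \subset U$, let $D(B)$ be the set of vertices joined to $B$ by $\omega$-open paths within $U$. The following lemma, a version of \cite[Lemma 4.1]{DERST}, finds a short piece of a given path whose cluster is likely to come next to both $C$ and $K$.

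\begin{Lemma}
\label{l:seed}
Let $(x_0,\ldots,x_n)$ be a self-avoiding path in the network, made of edges of $F$, with $n \geq 2$, $x_0 \in C$, $x_n \in K$ and $x_1,\ldots,x_{n-1} \in U$. Then there is a subpath $\sigma$ of $(x_1,\ldots,x_n)$, with at most $v$ edges, such that the set $B$ of its vertices in $U$ satisfies:
\begin{itemize}
\item[(a)] $\Pr[e(C,D(B)) = 0] \leq \delta^{1/2}$;
\item[(b)] either $\sigma$ ends at $x_n$, or $\E[e^{-J(D(B),K)}] \leq \delta^{1/2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $1 \leq i \leq n-1$, let $B_i := \{x_j : i \leq j \leq \min(i+v-1,n-1)\}$. The set $B_1$ satisfies (a), since $x_1$ is adjacent to $C$. Let $i$ be the largest index for which $B_i$ satisfies (a). If $i + v \geq n$, take $\sigma = (x_i,\ldots,x_n)$. Then $B = B_i$, and we are done.

Otherwise $B_{i+1}$ is a $v$-path that does not satisfy (a). Write $D := D(B_{i+1})$. If $e(C,D) = 0$ and all edges between $D$ and $K$ are closed, then $B_{i+1}$ is not connected to $\gh$. Hence
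\[
\E \big[ \1\{e(C,D) = 0\} \, e^{-J(D,K)} \big] \leq \delta.
\]
Both factors inside the expectation are decreasing functions of $\omega$. By the Harris inequality, $\Pr[e(C,D) = 0] \, \E[e^{-J(D,K)}] \leq \delta$. The first of these two terms exceeds $\delta^{1/2}$, so the second is at most $\delta^{1/2}$.

Take $\sigma = (x_i,\ldots,x_{i+v})$. Then $B$ contains both $B_i$ and $B_{i+1}$. Since $D(B)$ is increasing in $B$, both (a) and (b) hold.
\end{proof}

\section{Algorithm: Making contacts}
\label{s:contacts}

Given $C \subset \Lambda$ and a configuration on the network, delete all edges with an end in $C$, and let $\cK(C)$ be the cluster of $\gh$ in what remains. We call $\Psi(C) := e(C,\cK(C))$ the number of {\em contacts} of $C$. Fix $m \geq 1$, and set
\[
t := \lfloor \Phi(m)/(\ell+1) \rfloor .
\]
We now adapt \cite[Proposition 2.1]{DERST}.

\begin{Lemma}
\label{l:contacts}
Suppose $C \subset \Lambda$ and $|C \cap V(F)| \geq m$. Then in a $(1+2\eta)$-configuration, $\Pr[\Psi(C) \geq t] \geq e^{-bt/2}$.
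\end{Lemma}

\begin{proof}
Consider the edges of the network that come from $F$. Any set of them that separates $C \cap V(F)$ from $\gh$ contains $\partial_F W$ for some $W$ with $C \cap V(F) \subset W \subset \Lambda \cap V(F)$. By Menger's theorem there are therefore $t(\ell+1)$ edge-disjoint self-avoiding paths from $C$ to $\gh$ made of edges of $F$. Fix such paths, shortened so that each meets $C$ only at its first vertex.

Write the configuration as $\omega \cup \xi \cup \zeta$, where $\omega$ is a $1$-configuration, $\xi$ and $\zeta$ are $\eta$-configurations, and the three are independent. Our algorithm grows a set $K$, starting from $K = \{\gh\}$. As before, $U := \Lambda \setminus (C \cup K)$. Each step uses $\ell$ of the fixed paths, and at the start of each step the following will hold:
\begin{itemize}
\item[(1)] $K \subset \cK(C)$;
\item[(2)] we have not examined $\omega$ on any edge with both ends in $U$, nor $\xi$ on any edge with an end in $U$, nor $\zeta$ on any unused path.
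\end{itemize}
If $e(C,K) \geq t$, the algorithm stops and is successful. Otherwise it performs the following step.

Choose $\ell$ unused paths whose second vertex is not in $K$, by some deterministic rule. (We check below that this is possible.) Stop each of them at its first visit to $K$, and let $\sigma_1,\ldots,\sigma_\ell$ be the subpaths supplied by Lemma \ref{l:seed}. Examine $\zeta$ on these subpaths, and call $\sigma_i$ a {\em seed} if all its edges are $\zeta$-open. If there is no seed, the algorithm fails.

Otherwise let $\sigma$ be the first seed, and $B$ its set of vertices in $U$. Find $D := D(B)$ by examining $\omega$ on those edges inside $U$ that have an end in $D$. Then examine $\xi$ on the edges between $D$ and $K$. The step succeeds if $e(C,D) \geq 1$ and, in addition, either $\sigma$ ends in $K$ or some edge between $D$ and $K$ is $\xi$-open. In that case replace $K$ by $K \cup D$. If the step does not succeed, the algorithm fails.

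After a successful step, every vertex of $D$ is joined to $B$ in $\omega$, the set $B$ is connected in $\zeta$, and $D$ is joined to the old $K$ in $\xi \cup \zeta$. None of the edges involved has an end in $C$, so (1) persists. Every edge on which $\omega$ was examined has an end in the new $K$, and every edge on which $\xi$ was examined has both ends there. The fixed paths are edge-disjoint, so (2) persists too.

Each successful step increases $e(C,K)$. So when a step begins, fewer than $t$ steps have been made, and at most $(t-1)\ell$ paths have been used. At most $t-1$ paths have their second vertex in $K$, since their first edges are distinct and are counted by $e(C,K)$. This leaves at least $\ell+1$ paths to choose from.

We now bound the conditional probability that a step fails, given the earlier steps. By (2), everything examined in the step has its original law. Each $\sigma_i$ is a seed with probability at least $(1-e^{-b})^v \geq (b/2)^v$, independently of the others. So by \eqref{e:constants} there is no seed with probability at most $b/12$. Given the seed, Lemma \ref{l:seed}(a) shows that $e(C,D) = 0$ with probability at most $\delta^{1/2} \leq b/12$. If the seed does not end in $K$, then by Jensen's inequality and Lemma \ref{l:seed}(b), the probability that no edge between $D$ and $K$ is $\xi$-open is
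\[
\E[e^{-\eta J(D,K)}] \leq \big( \E[e^{-J(D,K)}] \big)^\eta \leq \delta^{\eta/2} = b/12.
\]
Thus each step succeeds with conditional probability at least $1 - b/4 \geq e^{-b/2}$. At most $t$ steps are needed, and if the algorithm is successful then $\Psi(C) \geq t$ by (1).
\end{proof}

A cluster with many contacts is unlikely to remain separate from $\gh$ after one more sprinkling. We use the comparison from \cite[Section 2]{DERST}, which in turn builds on \cite{H23}.

\begin{Proposition}
\label{p:round}
Assume \eqref{e:hyp}, and set $\beta' := (1+3\eta)\beta$ and $h' := (1+3\eta)h$. Then for every finite non-empty $W \subset V(X)$ and every $m \geq 1$,
\begin{align}
\E^{\beta'} \big[ e^{-h' N_W} \1\{m \leq N_W < \infty\} \big] \leq \exp(1 - c\,\Phi(m)).
\label{e:round}
\end{align}
\end{Proposition}

\begin{proof}
Take $\Lambda \supset W$. Let $\omega_1$ be a $(1+2\eta)$-configuration, let $\chi$ be an independent $\eta$-configuration, and put $\omega_2 := \omega_1 \cup \chi$. Let $C$ be the set of vertices connected to $W$ in $\omega_2$. Define
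\[
\cE_0 := \{\gh \notin C, \ |C \cap V(F)| \geq m\}, \qquad
\cE := \cE_0 \cap \{\Psi(C) \geq t\},
\]
where $\Psi$ is computed in $\omega_1$. For fixed $C_0 \subset \Lambda$, the event $\{C = C_0\}$ depends only on edges with an end in $C_0$, while $\Psi(C_0)$ depends only on the other edges. Summing over $C_0$ and using Lemma \ref{l:contacts}, we obtain
\begin{align}
\Pr[\cE] \geq e^{-bt/2} \, \Pr[\cE_0].
\label{e:lower}
\end{align}

For an upper bound, let $\cK$ be the cluster of $\gh$ in $\omega_1$. Let $C'$ be the set of vertices connected to $W \setminus \cK$ by $\omega_2$-open paths avoiding $\cK$. Both $\cK$ and $C'$ are determined by $\omega_1$ and the values of $\chi$ on edges with no end in $\cK$. If $\gh \notin C$, then $C$ is disjoint from $\cK$, so that $C = C'$ and $\cK(C) = \cK$. Hence on $\cE$ there are at least $t$ real edges between $C'$ and $\cK$, and all of them are $\chi$-closed. Conditioning on $C'$ and $\cK$ gives $\Pr[\cE] \leq e^{-bt}$.

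Together with \eqref{e:lower}, this shows that $\Pr[\cE_0] \leq e^{-bt/2} \leq \exp(1 - c\,\Phi(m))$. Now $\Pr[\cE_0]$ is given by \eqref{e:ghost} with $\lambda = 1+3\eta$. Letting $\Lambda$ increase to $V(X)$ yields \eqref{e:round}.
\end{proof}

\section{Iterating the algorithm}
\label{s:iterate}

Roughly speaking, \eqref{e:hyp} says that clusters usually reach size $1/h$, where size means the number of vertices in $F$. The conclusion \eqref{e:round} says that after sprinkling, a cluster of that size is unlikely to stop before size $c\,\Phi(1/h)/h$. If $\Phi$ grows like a power, then repeating this makes the size grow doubly exponentially. That is fast enough to absorb the deterioration of $c$ as the sprinkling is reduced.

\begin{Theorem}
\label{t:criterion}
Let $0 < p < q < 1$. There exists $\delta_* > 0$ such that for all $\kappa > 0$, $a \in (0,1]$ and $v_0 \in \N$, there exist $M < \infty$ and a function $f$ with $f(w) \to 0$ as $w \to \infty$, for which the following holds. Suppose that $F$ is a subgraph of a graph $X$, with $\Phi(m) \geq \kappa m^a$ for all $m \geq 1$, and that
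\begin{align}
\Pr_p[N_\pi < M] \leq \delta_* \quad \text{for every $v_0$-path } \pi.
\label{e:crit}
\end{align}
Then $\Pr_q[K_W \text{ is finite}] \leq f(|W|)$ for all finite non-empty $W \subset V(F)$. In particular, $p_c(X) \leq q$.
\end{Theorem}

\begin{proof}
We first choose the constants. Let $\beta_0 := -\log(1-p)$ and $\beta_\infty := -\log(1-q)$. For $j \geq 0$ put
\[
\eta_j := \eta_0 (j+1)^{-2}, \qquad \beta_{j+1} := (1+3\eta_j)\beta_j,
\]
where $\eta_0 \in (0,1]$ is small enough that $\eta_0 \beta_\infty \leq 1$ and $\beta_j \leq \beta_\infty$ for all $j$. Let $b_j$ and $\delta_j$ be given by \eqref{e:constants} with $(\beta,\eta) = (\beta_j,\eta_j)$. Set $L_j := \log(2/\delta_j)$ and $\delta_* := \delta_0/2$. Once $v_j$ has been specified, we let $c_j$ be the constant $c$ in \eqref{e:constants} for $(\beta_j,\eta_j,v_j)$. Since $v_0$ is given, we can define
\[
f(w) := \exp(1 + 4L_0 - c_0 \kappa w^a) + \exp(-w^{a/2}/2).
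\]
For $j \geq 1$, let $v_j$ be the least positive integer with $f(v_j) \leq \delta_j/2$.

Below, $C_1,\ldots,C_4$ depend only on $p,q,\kappa,a,v_0$. We have $b_j \geq \eta_0\beta_0 (j+1)^{-2}$ and $f(w) \leq C_1 \exp(-w^{a/2}/2)$. It follows in turn that
\begin{align}
L_j \leq C_2 (j+1)^3, \qquad
v_j \leq C_3 (j+1)^{6/a}, \qquad
\log(1/c_j) \leq C_4 (j+1)^{1+6/a}.
\label{e:poly}
\end{align}
None of the quantities so far depends on $M$. Set $M_0 := M_1 := M$, and $M_{j+1} := M_j^{1+a/2}$ for $j \geq 1$. Then $\log M_j = (1+a/2)^{j-1} \log M$ for $j \geq 1$. By \eqref{e:poly} we may therefore fix $M \geq 2$ so large that
\begin{align}
c_j \kappa M_j^{a/2} \geq 2 + 4L_j \quad \text{for all } j \geq 1,
\qquad \text{and} \qquad
\sum_{j \geq 1} \exp(-M_j^{a/2}/2) \leq 1.
\label{e:Mchoice}
\end{align}

Next we describe one round of the iteration. Suppose, for some $j \geq 0$, that
\begin{align}
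\Pr^{\beta_j}[N_\pi < M_j] \leq \delta_j/2 \quad \text{for every $v_j$-path } \pi.
\label{e:Hj}
\end{align}
With $h := L_j/M_j$ we then have $\E^{\beta_j}[e^{-hN_\pi}] \leq \delta_j/2 + e^{-L_j} = \delta_j$. So Proposition \ref{p:round} applies. Since $h' \leq 4h$, it gives, for all $m \geq 1$ and all finite non-empty $W$,
\begin{align}
\Pr^{\beta_{j+1}}[m \leq N_W < M_{j+1}] \leq \exp \big( 1 + 4L_j M_{j+1}/M_j - c_j \kappa m^a \big).
\label{e:gain}
\end{align}

We claim that for all $j \geq 1$, and all $W \subset V(F)$ with $|W| = w \in \N$,
\begin{align}
\Pr^{\beta_j}[N_W < M_j] \leq \exp(1 + 4L_0 - c_0 \kappa w^a) + \sum_{i=1}^{j-1} \exp \big( -\max(w,M_i)^{a/2} \big).
\label{e:Ij}
\end{align}
Observe that the right side is at most $f(w)$. This follows from \eqref{e:Mchoice} and the inequality $\max(w,M_i)^{a/2} \geq (w^{a/2} + M_i^{a/2})/2$.

Assumption \eqref{e:crit} is \eqref{e:Hj} for $j = 0$. Since $N_W \geq w$ and $M_1 = M_0$, taking $j=0$ and $m = w$ in \eqref{e:gain} proves the claim for $j = 1$.

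Suppose the claim holds for some $j \geq 1$. Applying it to $v_j$-paths and using $f(v_j) \leq \delta_j/2$, we obtain \eqref{e:Hj}, and hence \eqref{e:gain}. Take $m := \max(w,M_j)$. Then $M_{j+1}/M_j = M_j^{a/2} \leq m^{a/2}$, and $c_j \kappa m^a \geq (2+4L_j) m^{a/2}$ by \eqref{e:Mchoice}. So the right side of \eqref{e:gain} is at most $\exp(-m^{a/2})$. Using $N_W \geq w$ and the monotonicity of $N_W$, we get
\begin{align*}
\Pr^{\beta_{j+1}}[N_W < M_{j+1}]
& \leq \Pr^{\beta_{j+1}}[N_W < M_j] + \Pr^{\beta_{j+1}}[m \leq N_W < M_{j+1}] \\
& \leq \Pr^{\beta_j}[N_W < M_j] + \exp(-m^{a/2}).
\end{align*}
This proves the claim for $j+1$, and completes the induction.

Finally, $\beta_j \leq \beta_\infty$, so $\Pr_q[N_W < M_j] \leq f(|W|)$ for every $j \geq 1$. Let $j \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The sequence $p_c(S_k(A))$ is nonincreasing. By Lemma \ref{l:return}, each of its terms is at least $p_c(A;G)$.

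For the opposite inequality we may assume $p_c(A;G) < 1$. Let $p_c(A;G) < p < q < 1$, and let $F = S_r(A)$ be as in Section \ref{s:prelim}. Take $\kappa$ from Lemma \ref{l:iso}, and $a = 1/2$. We make the remaining choices in this order:
\begin{itemize}
\item $\delta_*$ from Theorem \ref{t:criterion};
\item $v_0 := v$ from Lemma \ref{l:start}, with $\delta = \delta_*$;
\item $M$ and $f$ from Theorem \ref{t:criterion};
\item $k \geq r$ from Lemma \ref{l:start}, for this $M$.
\end{itemize}
Since $A \subset V(F)$, Lemma \ref{l:start} shows that \eqref{e:crit} holds with $X = S_k(A)$. Hence for all finite non-empty $W \subset V(F)$,
\begin{align}
\Pr_q[W \text{ meets no infinite cluster of } S_k(A)] \leq f(|W|).
\label{e:slabbound}
\end{align}
In particular $p_c(S_k(A)) \leq q$. As $q > p_c(A;G)$ was arbitrary, \eqref{e:main} follows.
\end{proof}

\section{Subgroups and finite intersections}
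\label{s:applications}

We first deduce the statement about groups. The edges of $G$ are the pairs $\{x,xs\}$ with $s$ in a finite symmetric generating set, and $\Gamma$ acts on the left. Thus $H$ is an orbit of its own action.

\begin{proof}[Proof of Corollary \ref{c:groups}]
Let $H_k$ be the set of elements of $H$ in the component of $S_k(H)$ containing the identity $o$. This is the stabilizer of that component in $H$, and it acts on the component freely, with finitely many orbits. By the \v{S}varc--Milnor lemma, $H_k$ is finitely generated and quasi-isometric to the component. The groups $H_k$ increase to $H$, so each finitely generated subgroup of $H$ lies in one of them. A finitely generated group has at most linear growth if and only if it is virtually cyclic. Hence $H$ is thin if and only if all its finitely generated subgroups are virtually cyclic. By Theorem \ref{t:main}, it remains only to identify $p_c(H;G)$ for infinite $H$ in cases (i) and (ii).

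Case (ii) follows from \cite[Theorem 1.7 and Proposition 1.9]{HP24}. These say that for amenable $H$ there is almost surely at most one cluster meeting $H$ infinitely often, and that for infinite normal $H$ there is exactly one such cluster if and only if there is exactly one infinite cluster.

Case (i) is an application of the Burton--Keane argument \cite{BK89}. Clearly $p_c(H;G) \geq p_c(G)$. Let $p > p_c(G)$, and suppose that almost surely every cluster meets $H$ in a finite set. Then the infinite cluster cannot be unique. If it were, the Harris inequality would bound $\Pr_p[o \leftrightarrow x]$ away from zero, and with positive probability $o$ would be connected to infinitely many $x \in H$. When $\Gamma$ is amenable this already contradicts the Burton--Keane theorem.

Suppose instead that $H$ is normal and $Q := \Gamma/H$ is amenable, with quotient map $\psi$. There are infinitely many infinite clusters. So with some probability $\rho > 0$ the vertex $o$ is a trifurcation, meaning that its removal splits its cluster into at least three infinite pieces (see \cite[Chapter 7]{LP}). For finite non-empty $R \subset Q$, let $|\partial R|$ be the number of pairs $(u,s)$ with $u \in R$, $s$ a generator and $u\psi(s) \notin R$.

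By invariance, every cluster meets every coset of $H$ in a finite set. So for each $z \in Q$, every cluster $D$ of the configuration restricted to $\psi^{-1}(zR)$ is finite. By the counting argument of \cite{BK89}, the number of trifurcations in $D$ is at most the number of open edges leaving $D$. For each $z$ and $D$, let every trifurcation in $D$ divide a unit mass equally among these edges, and send each share to the end of the edge that lies in $D$. The mean mass sent by $o$ is $\rho|R|$, while $o$ receives at most $|\partial R|$. The mass-transport principle \cite[Section 8.1]{LP} gives $\rho \leq |\partial R|/|R|$ for all $R$. This contradicts the amenability of $Q$.
\end{proof}

For $p < p_c(H;G)$, the size of the intersection of a cluster with $H$ has an exponential tail \cite[Theorem 1.8]{HP24}. Our last result is a counterpart for the whole of the relative supercritical phase. When $A$ is the entire vertex set of a transitive graph, it is the volume bound of \cite{DERST}.

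\begin{Theorem}
\label{t:tail}
Let $G$ and $A$ be as in Theorem \ref{t:main}, and let $F$ and $\Phi$ be as in Section \ref{s:prelim}. Let $K_o$ be the cluster of $o \in A$ in $G$. Then for $p_c(A;G) < p < 1$,
\begin{align}
\limsup_{m \to \infty} \frac{1}{\Phi(m)} \log \Pr_p[m \leq |K_o \cap A| < \infty] < 0.
\label{e:tail}
\end{align}
\end{Theorem}

\begin{proof}
Choose $\eta \in (0,1]$ and $\beta$ with $(1+3\eta)\beta = -\log(1-p)$, taking $\eta$ small enough that $\eta\beta \leq 1$ and $1 - e^{-\beta} > p_c(A;G)$. Let $\delta$ be as in \eqref{e:constants}. By \eqref{e:slabbound} with $q = 1 - e^{-\beta}$, there exist $k_0 \geq r$ and $v$ such that every $v$-path meets an infinite cluster of $S_{k_0}(A)$ with $\Pr^\beta$-probability at least $1 - \delta$.

Therefore \eqref{e:hyp} holds with $X = S_k(A)$, for every $k \geq k_0$ and every $h > 0$. Apply Proposition \ref{p:round} with $W = \{o\}$, and let $h \downarrow 0$. Writing $N^{(k)}$ for $N_{\{o\}}$ computed in $S_k(A)$, we obtain
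\[
\Pr_p[m \leq N^{(k)} < \infty] \leq \exp(1 - c\,\Phi(m)),
\]
where $c > 0$ depends on neither $k$ nor $m$.

Suppose that $m \leq |K_o \cap A| < \infty$. Then for all large $k$, the cluster of $o$ in $S_k(A)$ meets $A$ in exactly the set $K_o \cap A$. By Lemma \ref{l:return} this cluster is almost surely finite, so $m \leq N^{(k)} < \infty$. Fatou's lemma now gives $\Pr_p[m \leq |K_o \cap A| < \infty] \leq \exp(1 - c\,\Phi(m))$, and \eqref{e:tail} follows since $\Phi(m) \to \infty$.
\end{proof}

If $A = H$ is a finitely generated subgroup, then $F$ is quasi-isometric to $H$ for large $r$. The decay in Theorem \ref{t:tail} is then exponential in $m$ when $H$ is non-amenable, and at least as fast as $\exp(-cm^{1-1/n})$ when $H \cong \Z^n$ with $n \geq 2$. The bound uses only the isoperimetry of $H$, and we do not claim that it is of the correct order for every ambient group.

\end{document}
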